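# A short proof of Burns–Krantz rigidity on bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zimmer proved that a holomorphic self-map of a bounded convex domain with $C^2$ boundary is the identity if $f(z)=z+o(|z-\xi|^4)$ at a boundary point $\xi$. We give a short proof that uses only the Schwarz lemma, the Phragmén–Lindelöf principle and Liouville's theorem. It yields the sharp exponent $3$ and needs no convexity or pseudoconvexity: an interior ball at $\xi$ suffices. In particular, it proves the Burns–Krantz conjecture for bounded domains. We also give a short proof of Zimmer's second rigidity theorem, on automorphisms, with a smaller exponent.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^d$ is a bounded domain, $\xi\in\partial\Omega$, and $f:\Omega\to\Omega$ is holomorphic. We write $B(p,\rho)$ for an open Euclidean ball and put $\delta(z)=\operatorname{dist}(z,\partial\Omega)$. The question is when
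$$f(z)=z+o(|z-\xi|^m)\qquad(z\to\xi)$$
forces $f=\mathrm{id}$.

### Previous results

Burns and Krantz [BK] proved that $m=3$ suffices on the disc and on smooth strongly pseudoconvex domains. This is sharp: the self-map
$$\frac{1+3z^2}{3+z^2}=z+\frac{(1-z)^3}{3+z^2}$$
of the disc is not the identity. A conjecture attributed to them asserts that some $m$ works at each boundary point of a pseudoconvex domain of finite type; see [H1, p. 312] and [Z, Conjecture 1.3].

Huang [H2] treated strongly pseudoconvex points of bounded domains with $m=3$. He also treated convex domains of finite type, with $m$ greater than five times the line type. Baracco, Zaitsev and Zampieri [BZZ] proved local and nontangential versions in the strongly pseudoconvex case. The first main theorem of Zimmer's paper removed the finite type assumption.

> **Theorem** (Zimmer [Z, Theorem 1.5]). If $\Omega$ is convex with $C^2$ boundary and $f(z)=z+o(|z-\xi|^4)$, then $f=\mathrm{id}$.

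His proof uses Lempert's complex geodesics and their left inverses, the boundary behaviour of the Gromov product of the Kobayashi distance, an inequality of Christodoulou and Short, and the Luzin–Privalov theorem.

The best result for convex domains, and the simplest earlier proof of Zimmer's theorem that I know, is due to Lou, Qiao, Wang and Zhong [LQWZ]. They obtain $m=3$ at Dini-smooth points of convex domains, assuming the estimate only in one nontangential region. At an arbitrary boundary point of a convex domain they obtain every $m>1+2\pi/\theta_\xi$, where $\theta_\xi$ is the supremum of the openings of the sectors in which complex lines through the vertex meet the open tangent cone. Their proof combines Lempert's theorem, nonlinear resolvents, estimates for the Kobayashi metric, and a spectral radius inequality. It uses convexity throughout.

### What is new

**Theorem 1.** *Let $\Omega\subset\mathbb C^d$ be a bounded domain that contains an open ball $B$ with $\xi\in\partial B$. If $f:\Omega\to\Omega$ is holomorphic and $f(z)=z+o(|z-\xi|^3)$ as $z\to\xi$ in $B$, then $f=\mathrm{id}$.*

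A $C^2$ boundary has an interior ball at every point. So Theorem 1 contains Zimmer's theorem and its finite type refinement [Z, Theorem 1.7]. It also proves the Burns–Krantz conjecture for bounded domains, with $m=3$. I know of no earlier proof of that conjecture.

Section 2 contains the whole proof of Theorem 1. It uses no invariant metrics or complex geodesics, and does not use the Burns–Krantz theorem for the disc. The idea is to average the iterates of $f$ into an entire function of a time parameter, and then show that this function is bounded.

The other two sections are supplements. For a unit vector $v$ and $0<\theta\le\pi/2$, a *cone with axis $v$ and half-angle $\theta$* means a set
$$\{z:\ 0<|z-\xi|<r_0,\ \angle(z-\xi,v)<\theta\}.$$
Section 3 shows that the same argument removes convexity from both boundary rigidity theorems of [LQWZ].

**Theorem 2.** *Suppose that $\Omega$ contains a cone $\mathcal C$ with axis $v$, however narrow. Then $f=\mathrm{id}$ in each of the following cases.*

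*(a) Near $\xi$, the boundary is $C^1$ with Dini continuous normal, $v$ is the inner normal at $\xi$, and $f(z)=z+o(|z-\xi|^3)$ in $\mathcal C$.*

*(b) $\Omega$ contains a plane sector $\{\xi+\lambda v:0<|\lambda|<r,\ |\arg\lambda|<\theta\}$ with $0<\theta\le\pi$, and $f(z)=z+o(|z-\xi|^{1+\pi/\theta})$ in $\mathcal C$.*

Section 4 proves Zimmer's second main theorem [Z, Theorems 1.13 and 11.1] in the following stronger form.

**Theorem 3.** *Suppose that $\Omega$ contains a cone of half-angle $\theta$ at $\xi$. Let $g$ be a complete Riemannian metric on $\Omega$ with sectional curvature in $[-\kappa,\kappa]$, where $\kappa>0$. Suppose that for some $a,A>0$,*
$$a|X|\le |X|_g\le A|X|/\delta(z)\qquad(z\in\Omega,\ X\in T_z\Omega).$$
*(If $g$ is Kähler, the lower bound need not be assumed.) If $\varphi$ is an isometry of $g$ and*
$$\varphi(z)=z+o(|z-\xi|^m),\qquad m=2+\frac{\sqrt\kappa\,A}{\sin\theta},$$
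*then $\varphi=\mathrm{id}$.*

Zimmer assumes that $\varphi$ is also biholomorphic, and that the error is $O(|z-\xi|^L)$ with $L>4d+m$.

## 2. Proof of Theorem 1

Let $H=\{\zeta=x+iy:x>0\}$. We use the classical Phragmén–Lindelöf principle [C, Chapter VI, §4]:

> Let $G$ be holomorphic in a sector of opening $\alpha\le\pi$, with $\limsup|G|\le M$ at every finite boundary point. If $|G(\zeta)|\le Ce^{C|\zeta|^\beta}$ for some $C$ and some $0\le\beta<\pi/\alpha$, then $|G|\le M$.

On the Banach space $H^\infty(\Omega)$ of bounded holomorphic functions, define
$$\Delta h=h\circ f-h.$$
Fix $u\in H^\infty(\Omega)$ with $|u|\le1$, write $f^n$ for the $n$-th iterate of $f$, and put
$$U(z,t)=(e^{t\Delta}u)(z)=\sum_{k\ge0}\frac{t^k}{k!}\,\Delta^ku(z)=e^{-t}\sum_{n\ge0}\frac{t^n}{n!}\,u(f^n(z)).$$
This function is holomorphic on $\Omega\times\mathbb C$. The second series gives
$$|U(z,t)|\le e^{|t|-\operatorname{Re}t}.\tag{1}$$
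The first series gives a better bound where $f$ is close to the identity.

**Lemma 4.** *Suppose that $B(p,\rho)\subset\Omega$ and that $|f(z)-z|\le\eta\rho$ on this ball. Then $|U(p,t)|\le2$ whenever $\eta|t|\le1/12$.*

*Proof.* It suffices to prove that
$$|\Delta^ku(p)|\le(2k\eta)^k\qquad(k\ge1),\tag{2}$$
because $k^k\le e^kk!$ then gives $|U(p,t)|\le\sum_{k\ge0}(2e\eta|t|)^k\le2$.

If $k\eta\ge1$, then (2) follows from $\|\Delta\|\le2$. Suppose that $k\eta<1$. Let $B_0=\{p\}$, let $B_j=B(p,j\rho/k)$ for $1\le j\le k$, and write $\|h\|_j=\sup_{B_j}|h|$.

If $z\in B_j$ with $j<k$, then $B(z,\rho/k)\subset B_{j+1}$ and $|f(z)-z|\le k\eta\cdot\rho/k<\rho/k$. The Schwarz lemma, applied to $h-h(z)$ on the ball $B(z,\rho/k)$, therefore gives
$$\|\Delta h\|_j\le2k\eta\,\|h\|_{j+1}\qquad(h\in H^\infty(\Omega)).$$
Applying this $k$ times proves (2). ∎

**Lemma 5.** *Let $G$ be holomorphic on $H$ and bounded on the positive real axis. If $|G(x+iy)|\le e^{Kx^2}$ on $H$ for some $K\ge0$, then $|G|\le1$.*

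*Proof.* Let $M\ge1$ bound $|G|$ on the positive real axis. For $s>0$, the function $G(\zeta)e^{iK\zeta^2/(2s)}$ has modulus $|G(\zeta)|e^{-Kxy/s}$. This is at most $M$ on both edges of the sector $0<y<sx$. The sector has opening less than $\pi/2$, so Phragmén–Lindelöf with $\beta=2$ gives $|G|\le Me^{Kxy/s}$ inside it.

Letting $s\to\infty$ gives $|G|\le M$ for $y>0$. The same holds for $y<0$ by symmetry. Thus $G$ is bounded on $H$. Since $\limsup|G|\le1$ at each point of the imaginary axis, Phragmén–Lindelöf on $H$ gives $|G|\le1$. ∎

**Proposition 6.** *Let $\psi:H\to\Omega$ be holomorphic. Suppose that for all large real $x$ there is a ball $B(\psi(x),\rho_x)\subset\Omega$ on which $|f(z)-z|\le\eta_x\rho_x$, where $\eta_x=o(x^{-2})$. Then $f$ fixes every point of $\psi(H)$.*

*Proof.* For $a,b\in\mathbb R$, put
$$G(\zeta)=U\bigl(\psi(\zeta),\,(a+ib\zeta)^2\bigr).$$
Since $|w^2|-\operatorname{Re}(w^2)=2(\operatorname{Im}w)^2$, inequality (1) gives $|G(x+iy)|\le e^{2b^2x^2}$. Since $\eta_x|a+ibx|^2\to0$, Lemma 4 gives $|G(x)|\le2$ for large $x$. So Lemma 5 applies, and $|G|\le1$ on $H$. This bound does not depend on $a$ or $b$.

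Now fix $\zeta\in H$ and let $p=\psi(\zeta)$. As $a$ and $b$ range over $\mathbb R$, the number $a+ib\zeta$ ranges over all of $\mathbb C$, and so does its square. Hence the entire function $t\mapsto U(p,t)$ is bounded. By Liouville's theorem it is constant, so
$$0=\partial_tU(p,0)=u(f(p))-u(p).$$
Taking for $u$ small multiples of the coordinate functions gives $f(p)=p$. ∎

*Proof of Theorem 1.* Translate so that $\xi=0$, and let $q\in B$. The complex line $\mathbb Cq$ meets $B$ in a disc with $0$ on its boundary circle. Let $w$ be the point of this circle opposite to $0$. Then $\psi(\zeta)=w/(1+\zeta)$ maps $H$ onto the disc.

Choose $c>0$ with $B(w/2,c)\subset B$. For $x\ge1$, scaling towards $0$ by the factor $2/(1+x)$ shows that
$$B(\psi(x),\rho_x)\subset B,\qquad \rho_x=\frac{2c}{1+x}.$$
On this ball $|z|=O(1/x)$, so $|f(z)-z|=o(x^{-3})=o(x^{-2})\,\rho_x$. Proposition 6 gives $f(q)=q$. Thus $f=\mathrm{id}$ on $B$, and hence on $\Omega$. ∎

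**Sources of the ideas.** Playing the iterates of $f$ against the boundedness of $\Omega$ is the idea of Cartan's uniqueness theorem. The function $U$ is the Borel (or Poisson) mean of the sequence $u\circ f^n$. The shrinking balls in Lemma 4 are a standard device, familiar from Ovsyannikov's approach to the Cauchy–Kovalevskaya theorem and from averaging theory for maps close to the identity. A rational function that is nonnegative on the boundary and has a pole at the contact point, like our $(a+ib\zeta)^2$, appears as a weight in the proof for the disc in [BZZ].

## 3. Proof of Theorem 2

We first note that a single map $\psi$ is enough.

**Lemma 7.** *Under the hypotheses of Proposition 6, $f=\mathrm{id}$.*

*Proof.* Each point $p\in\psi(H)$ is fixed by $f$. By Cauchy's estimate, the powers $(df_p)^n=d(f^n)_p$ are bounded, so the eigenvalues of $df_p$ lie in the closed unit disc. Hence
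$$h(\zeta)=\operatorname{Re}\operatorname{tr}\bigl(I-df_{\psi(\zeta)}\bigr)$$
is a nonnegative harmonic function on $H$.

Cauchy's estimate on $B(\psi(x),\rho_x)$ gives $h(x)=O(\eta_x)=o(x^{-2})$. Harnack's inequality gives $h(x)\ge h(1)/x$ for $x\ge1$. So $h(1)=0$, and every eigenvalue of $df_{\psi(1)}$ equals $1$. Since its powers are bounded, this matrix is $I$.

Cartan's uniqueness theorem says that a holomorphic self-map of a bounded domain with derivative $I$ at an interior fixed point is the identity. ∎

*Proof of Theorem 2.* In each case we construct a holomorphic map $\psi(\zeta)=\xi+\lambda(\zeta)v$ from $H$ into $\Omega$ such that $\lambda(x)\sim cx^{-\alpha}$ as $x\to+\infty$, with $c,\alpha>0$.

In case (b), take $\alpha=2\theta/\pi$ and $\lambda(\zeta)=r(1+\zeta)^{-\alpha}$.

In case (a), the slice $\{\lambda:\xi+\lambda v\in\Omega\}$ contains a Dini-smooth Jordan domain $D$ with $0\in\partial D$ and inner normal $1$ at $0$. Let $R$ be a Riemann map from the unit disc onto $D$ with $R(1)=0$. By the Kellogg–Warschawski theorem [P, Theorem 3.5], $R'$ extends continuously and without zeros to the closed disc. The direction of the normal gives $R'(1)<0$. Take $\alpha=1$ and $\lambda(\zeta)=R\bigl(\frac{\zeta-1}{\zeta+1}\bigr)$.

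In both cases the hypothesis reads $f(z)-z=o(|z-\xi|^{1+2/\alpha})$ in $\mathcal C$. For a small constant $c'>0$ and all large $x$, the ball $B(\psi(x),c'x^{-\alpha})$ lies in $\mathcal C$. On this ball $|f(z)-z|=o(x^{-\alpha-2})$, so Lemma 7 applies. ∎

If $\Omega$ is convex, the sector and the cone in (b) exist whenever $2\theta<\theta_\xi$. This recovers the range $m>1+2\pi/\theta_\xi$ of [LQWZ].

A cone of half-angle $\theta$ contains the sector in (b) with the same $\theta$. So (b) also gives Zimmer's applications to automorphisms [Z, Theorem 1.15, Corollary 1.16, Theorem 1.17]. They hold for every $L>1+\pi/\theta$, for all holomorphic self-maps, and without the squeezing, convexity or curvature assumptions.

## 4. Proof of Theorem 3

We keep Zimmer's plan of comparing a geodesic with its image under $\varphi$. His proof uses Ricci flow smoothing, derivative bounds in normal coordinates, and the Cheeger–Gromov–Taylor estimate. We need only textbook comparison geometry.

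Suppose first that $g$ is Kähler. Yau's Schwarz lemma [Y] says that a holomorphic map from a complete Kähler manifold with Ricci curvature bounded below to the Poincaré disc has bounded differential. Applied to small multiples of the coordinate functions, it gives the lower bound $a|X|\le|X|_g$. This use of Yau's lemma follows [Z].

Replacing $g$ by $\kappa g$, we may assume that $\kappa=1$. Write $d_g$ for the distance and $\operatorname{inj}$ for the injectivity radius. We use two standard facts about complete manifolds of curvature at most $1$ [dC, Chapters 10 and 13].

* **Rauch.** If $0<|X|_g<\pi$, then $|d(\exp_p)_XY|_g\ge\frac{\sin|X|_g}{|X|_g}|Y|_g$.
* **Klingenberg.** If $\operatorname{inj}(p)<\pi$, there is a geodesic loop at $p$ of length $2\operatorname{inj}(p)$.

**Step 1: $\operatorname{inj}(p)\ge c\,\delta(p)$ for a constant $c>0$.**

A nonconstant geodesic loop at $p$ cannot be contracted, with $p$ fixed, through loops of length less than $\pi$. Indeed, by Rauch's estimate and the Gauss lemma, such a homotopy would lift through $\exp_p$ to paths from $0$ with a common endpoint. But the geodesic lifts to a nontrivial segment, while the constant loop lifts to the point $0$.

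Consider a geodesic loop at $p$ of length $0<\ell\le a\delta(p)$. Its Euclidean length is at most $\ell/a$, so it lies in the closed Euclidean ball of radius $\delta(p)/2$ about $p$. Shrinking it linearly to $p$ gives loops of $g$-length at most $2A\ell/(a\delta(p))$. This number must therefore be at least $\pi$. By Klingenberg's result,
$$\operatorname{inj}(p)\ge\min\Bigl\{\pi,\ \frac{a\,\delta(p)}2,\ \frac{\pi a\,\delta(p)}{4A}\Bigr\}.$$
Since $\delta$ is bounded, the claim follows.

**Step 2: divergence of geodesics.**

For a $g$-unit vector $X$, write $\gamma_X(t)=\exp(tX)$. A Jacobi field along $\gamma_X$ satisfies $|J''|_g\le|J|_g$, so $|J|_g+|J'|_g$ grows by a factor of at most $e^t$ in time $t$. Let $X_\tau$, $0\le\tau\le1$, be a smooth path of unit vectors with base points $\sigma(\tau)$. Applying this bound to $J=\partial_\tau\gamma_{X_\tau}$ and integrating gives
$$d_g(\gamma_{X_0}(t),\gamma_{X_1}(t))\le e^t\int_0^1\Bigl(|\sigma'(\tau)|_g+\Bigl|\frac{DX_\tau}{d\tau}\Bigr|_g\Bigr)d\tau\qquad(t\ge0).\tag{3}$$

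**Step 3: every point is fixed.**

Fix $z_0\in\Omega$. Let $p=\xi+rv$, where $v$ is the axis of the cone and $r\to0^+$. For $r\le r_0/2$ we have $\delta(p)\ge r\sin\theta$. Integrating the upper bound for $g$ along the axis shows that $T=d_g(p,z_0)$ satisfies
$$e^T=O(r^{-A/\sin\theta})=O(r^{2-m}).$$

By Step 1 we can take $s=c_1r$, with $c_1>0$ fixed, so that for small $r$
$$2s\le\min\{1,\operatorname{inj}(p)\},\qquad s/a\le\tfrac14r\sin\theta.$$
If $d_g(p,z)\le s$, then $|z-p|\le\frac14r\sin\theta$, and hence $|\varphi(z)-z|=o(r^m)$ uniformly. For small $r$ we then have $\delta\ge\frac12r\sin\theta$ on the segment from $z$ to $\varphi(z)$. Therefore
$$\varepsilon:=\max_{d_g(p,z)\le s}d_g(z,\varphi(z))=o(r^{m-1}).$$
In particular $\varepsilon=o(s)$, because $m>2$.

Choose a unit vector $X$ at $p$ with $\gamma_X(T)=z_0$. At $q=\varphi(p)$ we have two unit vectors: $Y=d\varphi(X)$, and the parallel transport $Z$ of $X$ along a shortest geodesic from $p$ to $q$. Then $\gamma_Y=\varphi\circ\gamma_X$, and (3) gives
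$$d_g(\gamma_X(t),\gamma_Z(t))\le e^t\varepsilon.\tag{4}$$
Hence, for small $r$,
$$d_g(\gamma_Y(s),\gamma_Z(s))\le\varepsilon+e^s\varepsilon\le3\varepsilon<s.$$

A shortest geodesic between $\gamma_Y(s)$ and $\gamma_Z(s)$ thus stays in the open $g$-ball of radius $2s$ about $q$. Since $\operatorname{inj}(q)=\operatorname{inj}(p)\ge2s$, the map $\exp_q^{-1}$ is defined on that ball. By Rauch's estimate, its differential has norm at most $2$ there. So $s|Y-Z|_g\le6\varepsilon$, and the angle between $Y$ and $Z$ is at most $10\varepsilon/s$.

Apply (3) to the rotation of $Z$ into $Y$, and add (4), both at time $T$:
$$d_g(z_0,\varphi(z_0))=d_g(\gamma_X(T),\gamma_Y(T))\le e^T\Bigl(\varepsilon+\frac{10\varepsilon}{s}\Bigr)=O(r^{2-m})\cdot o(r^{m-2}).$$
Letting $r\to0$ gives $\varphi(z_0)=z_0$. ∎
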